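\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\ud}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\hQ}{\widehat Q}

\title[On the non-Brownian filtration of the rough Heston model]{On the non-Brownian filtration of the rough Heston model and of non-negative stochastic Volterra equations with jumps}
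\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study non-negative solutions of scalar stochastic Volterra equations with jumps whose completely monotone kernel explodes at zero. Under an integral condition, we prove that no solution exists in a filtration generated by countably many Brownian motions and a Poisson random measure. This holds however the driving noises are chosen in that filtration, and after any equivalent change of probability. In particular, the rough Heston model cannot be constructed on Wiener space, so its lack of pathwise uniqueness cannot be repaired by rewriting the equation. For the fractional kernel and the diffusion coefficient $x^\gamma$, the result covers the whole range $1/2\le\gamma<1/(2H+1)$. We also locate the transition for the Volterra alpha-stable Cox--Ingersoll--Ross equation. It has a pathwise unique strong solution if $K(t)=O(\log(1/t))$, and it has no solution in any such filtration if $K(t)\ge c\log^m(1/t)$ with $m>1$.
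\end{abstract}

\maketitle

\section{Introduction}

This paper deals with non-negative solutions of the scalar convolution equation
\begin{equation}\label{eq:SVE}
\begin{aligned}
X_t&=X_0+\int_0^tK(t-s)\,\mu(X_s)\,\ud s+\int_0^tK(t-s)\,\sigma(X_s)\,\ud B_s\\
&\quad+\int_0^t\int_EK(t-s)\,\eta(X_s,u)\,\widetilde N(\ud s,\ud u),
\end{aligned}
\end{equation}
driven by a Brownian motion $B$ and a compensated Poisson random measure $\widetilde N$. The example to keep in mind is the Volterra alpha-stable Cox--Ingersoll--Ross equation
\begin{equation}\label{eq:CIR}
X_t=X_0+\int_0^tK(t-s)\Bigl((a-\kappa X_s)\,\ud s+\sigma_0\sqrt{X_s}\,\ud B_s+\eta_0X_s^{1/\alpha}\,\ud L_s\Bigr).
\end{equation}
Here $a,\eta_0\ge0$, $\sigma_0>0$, $\kappa\in\R$, and $L$ is a centred $\alpha$-stable process without negative jumps, $\alpha\in(1,2)$. Take $\eta_0=0$ and the fractional kernel
\begin{equation}\label{eq:frac}
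K(t)=t^{H-1/2}/\Gamma(H+1/2),\qquad H\in(0,1/2).
\end{equation}
Then $X$ is the variance in the rough Heston model of El Euch and Rosenbaum \cite{EER19}. It exists as a weak solution and is unique in law \cite{AJLP19}.

Strong solutions are well understood for regular kernels, see \cite{AJEE19,PS23} for the continuous case. Alfonsi and Szulda \cite{AS24} proved strong existence and pathwise uniqueness for a class of equations \eqref{eq:SVE} that contains \eqref{eq:CIR} with any bounded completely monotone kernel. They raised the question of kernels that explode at zero \cite[Remark 2.8]{AS24}. For the kernel \eqref{eq:frac} and no jumps, Mytnik and Salisbury \cite{MS15} had obtained pathwise uniqueness when $\sigma$ is H\"older continuous of order $\gamma>1/(2H+1)$, see also \cite{PS22}. Very recently, Huber \cite{Hub26a} and Neuman \cite{Neu26} showed that pathwise uniqueness fails for the rough Heston variance. Xiong and Zheng \cite{XZ26} and Huber \cite{Hub26b} extended this to $\sigma(x)=x^\gamma$ with $\gamma<1/(2H+1)$. The latter paper also gives a criterion for other kernels with a singularity of power type.

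These results concern one particular equation, and they leave open whether the defect lies in the equation or in the process. Tanaka's equation $\ud X=\operatorname{sgn}(X)\,\ud B$ has no strong solution, yet it is solved on the space of a Brownian motion $W$ by $X=W$ and $B=\int\operatorname{sgn}(W)\,\ud W$. Equations with a bounded path-dependent drift and additive noise are solved on Wiener space after a change of probability. For branching processes, a well-chosen equation driven by a space-time white noise can be strongly well posed. This is the approach of Dawson and Li \cite{DL12}, and Xiong \cite{Xio13} carried it out for super-Brownian motion. One may therefore hope that some other equation, some richer noise or some equivalent probability produces the rough Heston dynamics. Any method that treats the model as a functional on Wiener space needs such a construction.

Our main result (Theorem \ref{thm:main}) is that there is none. Under an integral condition on $K$ and $\sigma$, Equation \eqref{eq:SVE} has \emph{no non-negative solution at all} in a filtration which, under some equivalent probability, is generated by countably many Brownian motions and a Poisson random measure. The noises $B$ and $N$ may be any Brownian motion and any Poisson measure of that filtration. The theorem uses neither an affine structure nor uniqueness in law. For the kernel \eqref{eq:frac} it applies to \eqref{eq:CIR}, and to $\sigma(x)=x^\gamma$ for all $\gamma\in[1/2,1/(2H+1))$.

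A second result (Theorem \ref{thm:strong}) extends the strong well-posedness of \eqref{eq:CIR} to unbounded kernels with $\int_0^1\ud t/(tK(t))=\infty$. For kernels of order $\log^m(1/t)$ the two theorems give a dichotomy: the equation is strongly well posed if $m\le1$, and it has no solution on Wiener--Poisson space if $m>1$. The theorems are not exactly complementary for general kernels, see Remark \ref{rem:gap}.

The closest results of this type are Tsirelson's theorem that Walsh's Brownian motion does not exist in a Brownian filtration \cite{Tsi97,BEKSY98}, and Warren's analogue for sticky Brownian motion \cite{War99}. We borrow their idea of comparing the solution with a copy built from a noise of correlation $\rho<1$. Their arguments rely on local times of Markov semimartingales, and the rough Heston variance is neither Markov nor a semimartingale. We use instead the resolvent of the first kind, as in \cite{AJLP19}, to regard the past of $X$ as an additional immigration. We call a time \emph{quiet} when a weighted integral of the past, which dominates this immigration, is bounded. A martingale inequality shows that quiet times have positive Lebesgue measure with positive probability. For the rough Heston variance this is close to the atom at zero found in \cite{BJ26}, see also \cite{FGW26}. The authors of \cite{BJ26} suggested that the time spent at zero should govern uniqueness.

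We then cut time at the instants where both copies are quiet. The mass that immigrates just after such an instant is asymptotically never shared by the two copies, however close $\rho$ is to $1$. The rest of the shared mass is bounded by the non-quiet time. Near a density point of the quiet set the copies therefore share almost nothing, whereas on a Wiener--Poisson space they must merge as $\rho\to1$.

Section \ref{sec:main} states the assumptions and the two theorems. Section \ref{sec:quiet} studies quiet times. Sections \ref{sec:nonex} and \ref{sec:strong} prove Theorems \ref{thm:main} and \ref{thm:strong}, and Section \ref{sec:app} gives the applications. Appendix \ref{app} recalls two facts on convolution kernels.

\section{Assumptions and main results}\label{sec:main}

We fix an arbitrary horizon $T>0$. Filtered probability spaces $(\Omega,\cF,\FF=(\cF_t)_{t\le T},\PP)$ satisfy the usual conditions and $\cF=\cF_T$. The data of Equation \eqref{eq:SVE} are the following:
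\begin{itemize}
\item an $\FF$-Brownian motion $B$, and an $\FF$-Poisson random measure $N$ on $[0,T]\times E$ with compensator $\ud t\,\pi(\ud u)$, where $\pi$ is a $\sigma$-finite measure, possibly zero, on a Polish space $E$;
\item a constant $X_0\ge0$ and Borel functions $\mu,\sigma:\R_+\to\R$ and $\eta:\R_+\times E\to\R_+$;
\item a completely monotone kernel $K:(0,\infty)\to(0,\infty)$ with $\int_0^1K(t)^2\,\ud t<\infty$.
\end{itemize}
We write $f*g(t)=\int_0^tf(t-s)g(s)\,\ud s$ and $\bar f(t)=\int_0^tf(s)\,\ud s$. The letter $C$ denotes deterministic constants that may change from line to line.

\begin{ass}\label{ass:coef}
We have $\mu(0)\ge0$, and there are $C_0>0$ and $q\in(1,2]$ such that
\[
|\mu(x)-\mu(0)|\le C_0\,x,\qquad\int_E\bigl(\eta(x,u)^q\wedge\eta(x,u)^2\bigr)\pi(\ud u)\le C_0\,\sigma(x)^2,\qquad x\ge0 .
\]
\end{ass}

Equation \eqref{eq:CIR} corresponds to $E=(0,\infty)$, $\pi(\ud u)=u^{-1-\alpha}\ud u$ and $\eta(x,u)=\eta_0x^{1/\alpha}u$. By a change of variable, it satisfies Assumption \ref{ass:coef} with any $q\in(1,\alpha)$.

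When $K$ is unbounded, $X$ is unbounded after each jump, so we cannot ask for c\`adl\`ag paths.

\begin{defn}\label{def:sol}
A \emph{non-negative solution} of \eqref{eq:SVE} is a predictable process $X\ge0$ such that $\EE\int_0^T(X_t+\sigma(X_t)^2)\,\ud t<\infty$ and \eqref{eq:SVE} holds almost surely for almost every $t\in[0,T]$.
\end{defn}

Under Assumption \ref{ass:coef}, the integrals in \eqref{eq:SVE} are then defined for almost every $t$, and
\[
M_t:=\int_0^t\sigma(X_s)\,\ud B_s+\int_0^t\int_E\eta(X_s,u)\,\widetilde N(\ud s,\ud u)
\]
is a martingale without negative jumps. If $\eta=0$ and $\sigma$ has linear growth, every continuous solution satisfies the moment condition of Definition \ref{def:sol}, see \cite[Lemma 3.1]{AJLP19}.

If $K(0+)=\infty$, there is a completely monotone, locally integrable function $\ell$ with $K*\ell=1$, called the resolvent of the first kind (Lemma \ref{lem:res}).

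\begin{ass}\label{ass:sing}
We have $K(0+)=\infty$, and there are $\gamma\ge1/2$ and $c_0>0$ such that $\sigma(x)^2\ge c_0\,(x\wedge x^{2\gamma})$ for all $x\ge0$ and
\begin{equation}\label{eq:crit}
\int_0^1\biggl(\bar K(t)^{-2\gamma}+\Bigl(\frac{\ell(t)}t\Bigr)^{\frac{2\gamma}{2\gamma+1}}\biggr)\ud t<\infty .
\end{equation}
\end{ass}

For the kernel \eqref{eq:frac} we have $\ell(t)=t^{-H-1/2}/\Gamma(1/2-H)$. Each of the two terms in \eqref{eq:crit} is then integrable exactly when $\gamma<1/(2H+1)$.

\begin{defn}\label{def:WP}
We call $(\Omega,\cF,\FF,\PP)$ a \emph{Wiener--Poisson space} if there is a probability $\PP_0$ equivalent to $\PP$ under which $\FF$ is the augmented filtration generated by three independent objects: an initial random variable $\xi$, a finite or countable family $W=(W^k)_k$ of independent Brownian motions, and a time-homogeneous Poisson random measure $\cN$ with $\sigma$-finite intensity on a Polish space of marks.
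\end{defn}

The objects $\xi$ and $\cN$ may be trivial. A space-time white noise is covered, since it amounts to a sequence of Brownian motions. Allowing $\PP\ne\PP_0$ does enlarge the class, because a Brownian filtration may cease to be Brownian under an equivalent probability \cite{DFST96}.

The main result is the following. It is proved at the end of Section \ref{sec:nonex}.

\begin{thm}\label{thm:main}
Let Assumptions \ref{ass:coef} and \ref{ass:sing} hold, and let $X_0+\mu(0)>0$. On a Wiener--Poisson space, Equation \eqref{eq:SVE} has no non-negative solution, for any choice of the $\FF$-Brownian motion $B$ and of the $\FF$-Poisson random measure $N$.
\end{thm}

The condition $X_0+\mu(0)>0$ cannot be dropped, since otherwise $X=0$ solves \eqref{eq:CIR}. Nor is it enough that $K(0+)=\infty$, as the next theorem shows.

\begin{thm}\label{thm:strong}
Suppose that $K\in L^p(0,1)$ for some $p>2$ and that
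\begin{equation}\label{eq:div}
\int_0^1\frac{\ud t}{t\,K(t)}=\infty .
\end{equation}
Then Equation \eqref{eq:CIR} has a non-negative solution adapted to the augmented filtration of $(B,L)$. Any two non-negative solutions driven by the same $(B,L)$ agree $\ud t\otimes\ud\PP$-almost everywhere.
\end{thm}

\section{Quiet times}\label{sec:quiet}

In this section Assumptions \ref{ass:coef} and \ref{ass:sing} hold, and $X$ is a non-negative solution on an arbitrary filtered space. For $0\le s\le t<T$ and $u>s$, we set
\begin{align*}
Y_t&:=X_0\,\bar\ell(t)+\int_0^t\mu(X_v)\,\ud v+M_t,&
Z_{s,t}&:=\int_s^t\ell(t-v)\,X_v\,\ud v,\\
g_s(u)&:=\mu(0)+X_0\,\ell(u)+\int_0^s|\ell'(u-v)|\,X_v\,\ud v,&
S_{s,t}&:=\int_s^tg_s(u)\,\ud u+M_t-M_s .
\end{align*}
One may think of $g_s$ as the rate of immigration after time $s$, including what is due to the past, and of $Z_{s,t}$ as the mass that descends from it. Since $\ell(0+)=\infty$, we can fix $h_0>0$ with $\ell(h_0)\ge2C_0$.

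\begin{lem}\label{lem:mass}
\begin{enumerate}
\item[(i)] Almost surely, $\ell*X(t)\le Y_t$ for all $t<T$, with equality for almost every $t$. For each fixed $t<T$, equality holds almost surely.
\item[(ii)] Fix $s<T$. Almost surely, $0\le Z_{s,t}\le2S_{s,t}$ for all $t\in[s,s+h_0]$ with $t<T$. For each fixed such $t$, we also have $S_{s,t}\le\frac32Z_{s,t}$ almost surely.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We integrate \eqref{eq:SVE} in time. The stochastic Fubini theorem gives
\[
\bar X(t)=X_0\,t+K*\Bigl(\int_0^\cdot\mu(X_v)\,\ud v+M\Bigr)(t).
\]
Convolving with $\ell$ and differentiating, we get $\ell*X=Y$ almost everywhere. The inequality for all $t$ follows from Fatou's lemma and the right-continuity of $Y$.

Next, $\EE[X_\cdot]\le X_0+K*(\mu(0)+C_0\EE[X_\cdot])$ almost everywhere, so $\EE[X_\cdot]$ is essentially bounded by Lemma \ref{lem:gron}. Hence $\EE[\ell*X(t)]$ is continuous in $t$, and so is $\EE[Y_t]$. These two functions agree almost everywhere, hence everywhere. Together with the inequality, this proves the last claim.

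(ii) By (i) and Tonelli's theorem, almost surely for all $t\in[s,T)$,
\[
Z_{s,t}\le Y_t-Y_s+\int_0^s\bigl(\ell(s-v)-\ell(t-v)\bigr)X_v\,\ud v=S_{s,t}+\int_s^t\bigl(\mu(X_v)-\mu(0)\bigr)\ud v,
\]
with almost sure equality for fixed $t$. If $t-s\le h_0$, the last integral is bounded in absolute value by $C_0\int_s^tX_v\,\ud v\le Z_{s,t}/2$.
\end{proof}

We now construct the weight that defines quiet times. The function $\psi$ below plays the role that a supersolution of the Riccati--Volterra equation plays in the affine case.

\begin{lem}\label{lem:weight}
There is a non-increasing, integrable $C^1$ function $\psi:(0,T]\to[1,\infty)$ such that $w:=\psi^{1+1/(2\gamma)}$ satisfies, for all $r\in(0,T]$ and $x\ge0$,
\begin{gather}
\ell(r)\le r\,w(r),\qquad|\ell'(r)|\le16\,w(r),\label{eq:w1}\\
e(r):=\int_0^r\bigl(\psi(r-y)-\psi(r)\bigr)\,|\ell'(y)|\,\ud y\le C\,w(r),\label{eq:w2}\\
w(r)\,x\le\psi(r)+c_0^{-1}\psi(r)^2\sigma(x)^2 .\label{eq:w3}
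\end{gather}
\end{lem}

\begin{proof}
Let $\chi$ be one plus the integrand in \eqref{eq:crit}. It is continuous, non-increasing and integrable on $(0,T]$. Define
\[
\psi(r):=2\int_0^1y\,\chi(ry)\,\ud y=\frac2{r^2}\int_0^ry\,\chi(y)\,\ud y .
\]
Then $\psi$ is $C^1$ and non-increasing, $\psi\ge\chi$, and $\int_0^T\psi\le2\int_0^T\chi$. Since $r^2\psi(r)$ is non-decreasing, we have $|\psi'(r)|\le2\psi(r)/r$ and $\psi(r/2)\le4\psi(r)$. As $2\gamma\ge1$, it follows that $w(r/2)\le16w(r)$ and $\psi\le w\le\psi^2$.

The bound $\psi\ge\chi$ gives $\ell(r)\le rw(r)$ and $\psi/\bar K\le w$. By convexity of $\ell$, we have $|\ell'(r)|\le2\ell(r/2)/r\le w(r/2)$. This proves \eqref{eq:w1}.

For $y\le r/2$ we have $\psi(r-y)-\psi(r)\le16\,y\,\psi(r)/r$. Moreover $\int_0^ry|\ell'(y)|\,\ud y\le\bar\ell(r)\le2r/\bar K(r)$ by Lemma \ref{lem:res}. So the range $y\le r/2$ contributes at most $32w(r)$ to $e(r)$. The range $y>r/2$ contributes at most $|\ell'(r/2)|\int_0^T\psi\le Cw(r)$. This proves \eqref{eq:w2}.

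Finally, $wx\le\psi^2x$, and also $wx=\psi\,(\psi x^{2\gamma})^{1/(2\gamma)}\le\psi+\psi^2x^{2\gamma}$. These two bounds give \eqref{eq:w3}.
\end{proof}

For $s\in(0,T)$, we define the $\cF_s$-measurable variable
\[
G_s:=\int_0^sw(s-v)\,X_v\,\ud v\in[0,\infty].
\]
By \eqref{eq:w1} the weight $w$ is not integrable at zero. So $G_s$ is finite only if $X$ is very small just before $s$.

\begin{prop}\label{prop:quiet}
For every $s\in(0,T)$, we have $\PP(G_s<\infty)>0$.
\end{prop}

\begin{proof}
Let $\varphi(u):=\psi(s-u)$, which is non-decreasing and $C^1$ on $[0,s)$. For $t<s$, integration by parts and Lemma \ref{lem:mass}(i) give
\[
\int_0^t\varphi\,\ud Y=\varphi(t)Y_t-\int_0^t\varphi'(u)Y_u\,\ud u\ge\int_0^tX_v\Bigl[\varphi(t)\ell(t-v)-\int_v^t\varphi'(u)\ell(u-v)\,\ud u\Bigr]\ud v .
\]
Since $y\ell(y)\to0$ as $y\to0$, a second integration by parts shows that the bracket equals
\[
\varphi(v)\ell(t-v)-\int_v^t\big(\varphi(u)-\varphi(v)\big)|\ell'(u-v)|\,\ud u\ \ge\ -e(s-v).
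\]
Put $I_t:=\int_0^t\varphi\,\ud M$ and $A_t:=\int_0^t\varphi(v)^2\sigma(X_v)^2\,\ud v$. By the definition of $Y$ and Assumption \ref{ass:coef},
\[
I_t\ge-\int_0^s\varphi(u)\bigl(X_0\ell(u)+\mu(0)\bigr)\ud u-\int_0^t(e+C_0\psi)(s-v)\,X_v\,\ud v .
\]
The first integral is finite because $\psi$ and $\ell$ are monotone and integrable. By \eqref{eq:w2}, \eqref{eq:w3} and $\psi\le w$, there is thus a constant $C_1$ such that, almost surely,
\begin{equation}\label{eq:line}
I_t\ge-C_1(1+A_t)\qquad\text{for all }t<s .
\end{equation}

By \eqref{eq:w3} we also have $G_s\le\int_0^T\psi+A_s/c_0$. Suppose that $G_s=\infty$ almost surely. Then $\tau:=\inf\{t:A_t=C_1+1\}<s$ almost surely. Let $\mathbb Q$ have as density with respect to $\PP$ the stochastic exponential of $-(C_1+1)\int_0^{\cdot\wedge\tau}\varphi(v)\sigma(X_v)\,\ud B_v$; Novikov's condition holds. For $t<s$, Girsanov's theorem shows that $I+(C_1+1)A$, stopped at $\tau\wedge t$, is a $\mathbb Q$-local martingale. By \eqref{eq:line} it is bounded below by $A-C_1$. It is therefore a supermartingale, and $\EE_{\mathbb Q}[A_{\tau\wedge t}]\le C_1$. Letting $t\uparrow s$ gives $C_1+1\le C_1$, which is absurd.
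\end{proof}

\section{Non-existence on Wiener--Poisson spaces}\label{sec:nonex}

We keep the assumptions of Section \ref{sec:quiet}, and we now suppose that the solution $X$ is defined on a Wiener--Poisson space. Let $D$ be the density process of $\PP$ with respect to $\PP_0$. It is a c\`adl\`ag $\PP_0$-martingale whose paths are bounded away from zero. Hence
\[
\Theta:=\int_0^TD_t^{-2}\,\ud\langle D^c\rangle_t<\infty\quad\text{almost surely},
\]
where $D^c$ is the continuous martingale part of $D$.

We use Tsirelson's perturbation of the noise \cite{Tsi97}. Take the product of $\Omega$ with a space carrying a copy $\widetilde W$ of $W$, and keep the notation $\PP_0$ and $\PP$ for the product measures. Let $\GG$ be the augmented filtration of $(\xi,W,\widetilde W,\cN)$. For $\rho\in(0,1)$, set
\[
W':=\rho\,W+\sqrt{1-\rho^2}\,\widetilde W .
\]
Under $\PP_0$, the triples $(\xi,W,\cN)$ and $(\xi,W',\cN)$ have the same law. Every $\cF_T$-measurable variable, event or process is a measurable function of the first triple, up to a null set. A prime denotes the same function of the second triple. We put $\PP':=D_T'\cdot\PP_0$ and write $\EE_0$ for the expectation under $\PP_0$. Three standard facts will be used.
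\begin{enumerate}
\item[(C1)] If $J$ is a c\`adl\`ag $(\FF,\PP_0)$-martingale, then $J$ and $J'$ are $(\GG,\PP_0)$-martingales. Indeed, the increments of $(W,\cN)$ and of $(W',\cN)$ after time $t$ are independent of the past of $\GG$ at $t$. Applied to $DM$, this shows that $M$ is a $(\GG,\PP)$-martingale and that $M'$ is a $(\GG,\PP')$-martingale.
\item[(C2)] By the martingale representation theorem, such a $J$ is the sum of $J_0$, of $J^c=\sum_k\int\phi^k\,\ud W^k$, and of an integral against the compensated measure of $\cN$. Therefore $\ud\langle J^c\rangle=|\phi|^2\ud t$, $\ud\langle J'^c\rangle=|\phi'|^2\ud t$ and $|\ud\langle J^c,J'^c\rangle|\le\rho\,|\phi|\,|\phi'|\,\ud t$.
\item[(C3)] If $F\in L^1(\cF_T,\PP_0)$, then $\EE_0|F'-F|\to0$ as $\rho\to1$. This is clear for the product of a bounded function of $(\xi,\cN)$ and a bounded continuous function of finitely many values of $W$. Such products are total in $L^1$, and $F\mapsto F'$ is an isometry.
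\end{enumerate}

Consider a small mass $x$ that evolves with $M$ in the first copy and with $M'$ in the second. The next lemma says that the two copies then have a macroscopic mass in common only to order $o(x)$.

\begin{lem}\label{lem:two}
Let $s<t<T$ and $x>0$. For $u\in[s,t]$, let $U_u$ be the process $x+M_u-M_s$ stopped at its first zero. For every $\GG$-stopping time $\tau$ with values in $[s,t]$, every $\delta\in(0,1]$ and all $k,m>0$,
\[
\EE_0\bigl[(U_\tau D_\tau)\wedge(U'_\tau D'_\tau)\,;\ U_\tau\ge\delta,\ \Theta\le k\bigr]\le x\,e^{-(1-\rho)m/8}+x^q\,\delta^{1-q}\,e^{2(1+C_0)(m+k)} .
\]
\end{lem}

\begin{proof}
Since $M$ has no negative jumps, $U$ is a non-negative $\PP$-martingale. So $J:=UD$ is a non-negative $\PP_0$-martingale. Before the first zero of $U$, define
\[
\Lambda_u:=\int_s^u\frac{\ud\langle J^c\rangle_v}{J_v^2},\qquad A_u:=\int_s^u\frac{\sigma(X_v)^2}{U_v^2}\,\ud v .
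\]
These are the continuous parts of the quadratic variations of $\log J$ and $\log U$. As $\log U=\log J-\log D$, we have $A\le2\Lambda+2\Theta$. The event in the statement lies in $\{U_\tau>0\}$, and we split it according to the size of $\Lambda_\tau$.

\emph{The case $\Lambda_\tau\ge m$.} We apply It\^o's formula under $\PP_0$ to $\sqrt{JJ'}$, up to the first time at which $J\wedge J'\le1/n$. The function $(y,y')\mapsto\sqrt{yy'}$ is concave, so the jump corrections are non-positive. By (C2), the continuous second-order term satisfies
\[
\sqrt{JJ'}\Bigl(-\frac{\ud\Lambda+\ud\Lambda'}8+\frac{\ud\langle J^c,J'^c\rangle}{4JJ'}\Bigr)\le-\frac{1-\rho}8\sqrt{JJ'}\,\ud\Lambda .
\]
Thus the stopped process $\sqrt{JJ'}\,e^{(1-\rho)\Lambda/8}$ is a non-negative supermartingale. Its initial expectation is $x\,\EE_0[\sqrt{D_sD'_s}]\le x$. Letting $n\to\infty$ with Fatou's lemma, and using $J\wedge J'\le\sqrt{JJ'}$, we get
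\[
\EE_0\bigl[J_\tau\wedge J'_\tau\,;\ U_\tau>0,\ \Lambda_\tau\ge m\bigr]\le x\,e^{-(1-\rho)m/8}.
\]

\emph{The case $\Lambda_\tau<m$.} Let $\theta:=\inf\{u\ge s:U_u\ge\delta\}$. We have $(1+y)^q-1-qy\le y^2\wedge y^q$ for $y\ge0$. When $0<U\le1$, Assumption \ref{ass:coef} shows that the drift of $U^q$ under $\PP$ is at most
\[
U^q\Bigl(\frac{\sigma(X)^2}{U^2}+\int_E\Bigl(\frac{\eta(X,u)}U\Bigr)^2\wedge\Bigl(\frac{\eta(X,u)}U\Bigr)^q\pi(\ud u)\Bigr)\le(1+C_0)\,U^q\,\frac{\sigma(X)^2}{U^2}.
\]
With the same localization as above, $U^qe^{-(1+C_0)A}$ stopped at $\theta$ is therefore a non-negative $\PP$-supermartingale. The event $\{U_\tau\ge\delta,\ \Theta\le k,\ \Lambda_\tau<m\}$ is contained in $O:=\{\theta\le\tau,\ A_\theta\le2(m+k)\}$, and $O$ is known at time $\theta\wedge\tau$. By optional stopping,
\[
\EE_0[J_\tau;O]=\EE[U_\tau;O]=\EE[U_\theta;O]\le\delta^{1-q}\,\EE[U_\theta^q;O]\le\delta^{1-q}e^{2(1+C_0)(m+k)}x^q .\qedhere
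\]
\end{proof}

Fix $R>0$, and define the event that time $u$ is quiet, together with a constant $R_1$:
\[
Q_u:=\{G_u\le R\},\qquad R_1:=\mu(0)+X_0\,\ell(T/2)+16R .
\]
The functions $\ell$ and $|\ell'|$ are non-increasing. So \eqref{eq:w1} shows that, for $T/2\le s\le u\le t<T$, on the event $Q_u$,
\begin{equation}\label{eq:onquiet}
g_u\le R_1,\qquad\int_s^u\ell(t-v)X_v\,\ud v\le(u-s)\int_s^uw(u-v)X_v\,\ud v\le(u-s)R .
\end{equation}

The following estimate is the core of the proof. Its statement involves only one copy of the solution.

\begin{prop}\label{prop:key}
Let $T/2\le s<t<T$ with $h:=t-s\le h_0$. Then
\[
\EE\bigl[Z_{s,t}\,;\ Q_s\setminus Q_t\bigr]\le2hR\,\PP(Q_s\setminus Q_t)+4R_1\int_s^t\PP(Q_s\setminus Q_u)\,\ud u .
\]
\end{prop}

\begin{proof}
Fix $\rho<1$, and put $\hQ_u:=Q_u\cap Q'_u$ and $\nu:=\PP+\PP'$.

\emph{Step 1: cutting time at the jointly quiet instants.} Let $n\ge1$ and $\Delta:=h/n$. By averaging over the shift, we can choose $v\in(0,\Delta)$ such that the points $s_j:=s+v+(j-1)\Delta$, $1\le j\le n$, satisfy
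\begin{equation}\label{eq:grid}
\Delta\sum_{j=1}^n\nu(\hQ_s\setminus\hQ_{s_j})\le\int_s^t\nu(\hQ_s\setminus\hQ_u)\,\ud u .
\end{equation}
Set $s_0:=s$. For $0\le i\le n$, let $\tau_i$ be the first $s_j$ with $j>i$ at which $\hQ_{s_j}$ occurs, and let $\tau_i:=t$ if there is none. This is a $\GG$-stopping time. The length $\tau_i-s_i$ is at most $\Delta$ times one plus the number of grid points in $(s_i,\tau_i)$, and none of these points is jointly quiet. The intervals $(s_i,\tau_i)$ for which $\hQ_{s_i}$ occurs are disjoint. Therefore
\begin{equation}\label{eq:count}
\sum_{i=0}^n\ind_{\hQ_{s_i}}(\tau_i-s_i-\Delta)^+\le\Delta\sum_{j=1}^n\bigl(1-\ind_{\hQ_{s_j}}\bigr).
\end{equation}

\emph{Step 2: splitting the mass.} Let $x:=R_1\Delta$. For $u\in[s_i,t]$, let $U^i_u$ be the process $x+M_u-M_{s_i}$ stopped at its first zero, and put
\[
V^i_u:=x+R_1(u-s_i-\Delta)^++M_u-M_{s_i}-U^i_u .
\]
Thus $U^i$ accounts for the immigration during the first step after $s_i$, and $V^i$ for the later immigration. On $\hQ_{s_i}$, Lemma \ref{lem:mass}(ii) and \eqref{eq:onquiet} give
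\begin{equation}\label{eq:split}
0\le Z_{s_i,u}\le2S_{s_i,u}\le2(U^i_u+V^i_u),\qquad u\in[s_i,t].
\end{equation}
On that event we have $V^i\ge0$. Indeed, $V^i_u=R_1(u-s_i-\Delta)^+$ before the first zero of $U^i$, and $V^i=U^i+V^i\ge0$ afterwards.

By (C1), $V^i_u-R_1(u-s_i-\Delta)^+$ is a $(\GG,\PP)$-martingale starting from $0$. The same statements hold for the primed processes under $\PP'$. Optional stopping, \eqref{eq:count} and \eqref{eq:grid} yield
\begin{equation}\label{eq:late}
\EE_0\Bigl[\ind_{\hQ_s}\sum_{i=0}^n\ind_{\hQ_{s_i}}\bigl(V^i_{\tau_i}D_t+V'^i_{\tau_i}D'_t\bigr)\Bigr]\le R_1\int_s^t\nu(\hQ_s\setminus\hQ_u)\,\ud u .
\end{equation}

\emph{Step 3: the common mass.} On $\hQ_s$, let $i^*$ be the last index $i\le n$ for which $\hQ_{s_i}$ occurs. Then $\tau_{i^*}=t$. By \eqref{eq:onquiet} and \eqref{eq:split},
\[
Z_{s,t}\le hR+Z_{s_{i^*},t}\le hR+2U^{i^*}_t+2V^{i^*}_t,
\]
and likewise for $Z'_{s,t}$. We now bound each term indexed by $i^*$ by a sum over $i$ of non-negative terms. For $\delta\in(0,1]$, this gives on $\hQ_s$
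\begin{align*}
(Z_{s,t}D_t)\wedge(Z'_{s,t}D'_t)&\le hR\,(D_t+D'_t)+2\delta D_t+2\sum_{i=0}^n\ind_{\{U^i_{\tau_i}\ge\delta\}}\,(U^i_{\tau_i}D_{\tau_i})\wedge(U'^i_{\tau_i}D'_{\tau_i})\\
&\quad+2\sum_{i=0}^n\ind_{\hQ_{s_i}}\bigl(V^i_{\tau_i}D_t+V'^i_{\tau_i}D'_t\bigr).
\end{align*}
We integrate this inequality with respect to $\PP_0$ over $(\hQ_s\setminus\hQ_t)\cap\{\Theta\le k\}$. By Lemma \ref{lem:two}, the integral of the first sum is at most
\[
(n+1)\Bigl(\frac{R_1h}n\,e^{-(1-\rho)m/8}+\Bigl(\frac{R_1h}n\Bigr)^q\delta^{1-q}e^{2(1+C_0)(m+k)}\Bigr).
\]
Since $q>1$, this tends to zero if we let first $n\to\infty$ and then $m\to\infty$. The second sum is bounded by \eqref{eq:late}. Letting next $\delta\to0$ and $k\to\infty$, we obtain
\[
\EE_0\bigl[(Z_{s,t}D_t)\wedge(Z'_{s,t}D'_t)\,;\ \hQ_s\setminus\hQ_t\bigr]\le hR\,\nu(\hQ_s\setminus\hQ_t)+2R_1\int_s^t\nu(\hQ_s\setminus\hQ_u)\,\ud u .
\]

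\emph{Step 4: the limit $\rho\to1$.} The constants in the last inequality do not depend on $\rho$. We apply (C3) to $Z_{s,t}D_t$, to $D_T$ and to the indicators of the events $Q_u$. The left-hand side converges to $\EE[Z_{s,t};Q_s\setminus Q_t]$, and $\nu(\hQ_s\setminus\hQ_u)$ converges to $2\,\PP(Q_s\setminus Q_u)$ for every $u$. Dominated convergence concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that a non-negative solution exists on a Wiener--Poisson space. Put $r_0:=\mu(0)+X_0\ell(T)$, which is positive. Let $s\in[T/2,3T/4]$, $h<h_0\wedge(T/4)$ and $t:=s+h$. Since $g_s\ge r_0$ on $(s,T]$ and $M$ is a martingale, Lemma \ref{lem:mass}(ii) gives
\[
\EE[Z_{s,t};Q_s]\ge\tfrac23\,\EE[S_{s,t};Q_s]\ge\tfrac23\,r_0\,h\,\PP(Q_s).
\]
By \eqref{eq:w1}, we have $Z_{s,t}\le h\,G_{t,h}$, where $G_{t,h}:=\int_{t-h}^tw(t-v)X_v\,\ud v$. We use this bound on $Q_t$, and Proposition \ref{prop:key} on the complement of $Q_t$. After division by $h$,
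\[
\tfrac23\,r_0\,\PP(Q_s)\le\EE[G_{s+h,h};Q_{s+h}]+2R\,\PP(Q_s\setminus Q_{s+h})+\frac{4R_1}h\int_0^h\PP(Q_s\setminus Q_{s+v})\,\ud v .
\]

We integrate over $s\in[T/2,3T/4]$ and let $h\to0$. The integral of the first term on the right is at most $\int_{T/2}^T\EE[G_{t,h};Q_t]\,\ud t$. On $Q_t$ we have $G_{t,h}\le R$ and $G_{t,h}\downarrow0$, so this integral tends to zero. For each $\omega$, translations act continuously in $L^1$ on the function $s\mapsto\ind_{Q_s}(\omega)$. Hence $\int_{T/2}^{3T/4}\PP(Q_s\setminus Q_{s+v})\,\ud s\to0$ as $v\to0$, and the other two terms vanish in the limit as well.

We have shown that $\int_{T/2}^{3T/4}\PP(G_s\le R)\,\ud s=0$ for every $R$. Letting $R\to\infty$ contradicts Proposition \ref{prop:quiet}.
\end{proof}

\section{Pathwise uniqueness and strong existence}\label{sec:strong}

This section proves Theorem \ref{thm:strong} and is independent of Sections \ref{sec:quiet} and \ref{sec:nonex}. We apply the Yamada--Watanabe technique \cite{YW71} to a semimartingale approximation of the difference of two solutions. One application is not enough under \eqref{eq:div}. We therefore repeat it on a sequence of nearly disjoint ranges of values, and use that the total time spent in these ranges is bounded.

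The coefficients are those of \eqref{eq:CIR}. The function $\eta(\cdot,u)$ is non-decreasing. Since $|x^{1/\alpha}-y^{1/\alpha}|^\alpha\le|x-y|$, a change of variable gives
\begin{equation}\label{eq:holder}
|\mu(x)-\mu(y)|+|\sigma(x)-\sigma(y)|^2+\int_E|\eta(x,u)-\eta(y,u)|\wedge|\eta(x,u)-\eta(y,u)|^2\,\pi(\ud u)\le C|x-y| .
\end{equation}
Write $\|V\|:=\EE\int_0^T|V_t|\,\ud t$. For a predictable $X\ge0$ with $\|X\|<\infty$, let $\Xi(X):=\int_0^\cdot\mu(X_s)\,\ud s+M$, where $M$ is built from $X$ as in Section \ref{sec:main}. For $J\in L^2(0,T)$, we have
\begin{equation}\label{eq:conv}
\Bigl\|\int_0^\cdot J(\cdot-s)\,\ud\bigl(\Xi(X^1)-\Xi(X^2)\bigr)_s\Bigr\|\le C\,\|J\|_{L^2}\bigl(\|X^1-X^2\|+\|X^1-X^2\|^{1/2}\bigr).
\end{equation}
To see this, bound in $L^1$ the drift and the jumps with $|\eta(X^1,u)-\eta(X^2,u)|>1$. Bound the remaining terms by It\^o's isometry, and use \eqref{eq:holder}.

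For $\varepsilon\ge0$, let $K_\varepsilon(t):=K(t+\varepsilon)$, and let $c:=1/2-1/p$. By monotonicity of $K$ and H\"older's inequality,
\begin{equation}\label{eq:shift}
\int_0^T(K_\vartheta-K_\varepsilon)^2\le\int_0^T(K^2-K_\varepsilon^2)\le\int_0^\varepsilon K^2\le C\varepsilon^{2c},\qquad0\le\vartheta\le\varepsilon\le1 .
\end{equation}
For $j\ge1$, we put $b_j:=\exp(-2^j)$ and $\varepsilon_j:=b_j^{3/c}$.

\begin{prop}\label{prop:stab}
There is a constant $C$ with the following property. Let $1\le i\le n$ and $\vartheta_1,\vartheta_2\in[0,\varepsilon_n]$. Let $X^1$ and $X^2$ be non-negative solutions of \eqref{eq:CIR} with kernels $K_{\vartheta_1}$ and $K_{\vartheta_2}$, driven by the same $(B,L)$. Then
\[
\|X^1-X^2\|\le C\,b_i+C\Bigl(\sum_{j=i}^n\frac{2^j}{K(\varepsilon_j)}\Bigr)^{-1}.
\]
\end{prop}

\begin{proof}
Taking expectations in the equation, Lemma \ref{lem:gron} gives $\|X^1\|+\|X^2\|\le C$. Fix $j\in\{i,\dots,n\}$ and write $b=b_j$, $\varepsilon=\varepsilon_j$ and $k=K(\varepsilon)$. Set
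\[
V:=X^1-X^2,\qquad\Xi:=\Xi(X^1)-\Xi(X^2),\qquad U_t:=\int_0^tK_\varepsilon(t-s)\,\ud\Xi_s,\qquad d:=|V-U| .
\]
We apply \eqref{eq:conv} to each solution and to the zero process, for which $\Xi(0)_t=at$. With \eqref{eq:shift}, this gives $\|d\|\le C\varepsilon^c=Cb^3$.

\emph{Step 1: a convexity inequality.} The process $U=k\,\Xi+K_\varepsilon'*\Xi$ is a c\`adl\`ag semimartingale, and $\bar U=K_\varepsilon*\Xi$. By Lemma \ref{lem:res}, there is a non-negative, non-increasing $\ell_\varepsilon\in C^1([0,T])$ with $K_\varepsilon/k+K_\varepsilon*\ell_\varepsilon=1$. Hence $U/k+\ell_\varepsilon*U=\Xi$. For almost every $t$,
\[
(\ell_\varepsilon*U)'(t)=\ell_\varepsilon(t)\,U_t+\int_0^t|\ell_\varepsilon'(y)|\,(U_t-U_{t-y})\,\ud y .
\]
For a convex $C^1$ function $f$ with $f(0)=0$, it follows that $f'(U_t)(\ell_\varepsilon*U)'(t)\ge(\ell_\varepsilon*f(U))'(t)$. This inequality is classical in the theory of integro-differential equations, see e.g.\ \cite{Zac08}.

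We take for $f$ an even, convex $C^2$ function of Yamada--Watanabe type \cite[Appendix B]{AS24}, with
\[
f(0)=0,\qquad|y|\le b+f(y),\qquad|f'|\le1,\qquad f''(y)\le\frac{2^{1-j}}{|y|}\,\ind_{\{b^2\le|y|\le b\}} .
\]
Let $\Phi(t):=\EE\int_0^t|V_s|\,\ud s$. It\^o's formula and the convexity inequality give
\[
\frac1k\,\EE[f(U_t)]+\EE[\ell_\varepsilon*f(U)(t)]\le|\kappa|\,\Phi(t)+\|\iota\| .
\]
Here, with $\beta_t(u):=\eta(X^1_t,u)-\eta(X^2_t,u)$, the second-order term is
\[
\iota:=\frac k2f''(U)\bigl(\sigma(X^1)-\sigma(X^2)\bigr)^2+\frac1k\int_E\Bigl(f(U+k\beta(u))-f(U)-k\beta(u)f'(U)\Bigr)\pi(\ud u).
\]
Convolving with $K_\varepsilon\le K$, we get $\EE\int_0^tf(U_s)\,\ud s\le|\kappa|\,K*\Phi(t)+\bar K(T)\|\iota\|$. Since $|V|\le b+f(U)+d$, Lemma \ref{lem:gron} yields
\begin{equation}\label{eq:V}
\|V\|\le C\bigl(b+\|\iota\|\bigr).
\end{equation}

\emph{Step 2: the second-order term.} We bound the jump integrand by Taylor's formula when $|\beta(u)|\le1$, and by $2k|\beta(u)|$ otherwise. Then we use \eqref{eq:holder}.

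If $UV\le0$, then $|V|\le d$. As $f''\le2^{1-j}b^{-2}$, we get $\iota\le C\,(2^{-j}kb^{-2}+1)\,d$.

If $UV>0$, then $U\beta(u)\ge0$ by monotonicity of $\eta$. So $\iota=0$ when $|U|>b$. When $|U|\le b$, we have $f''\le2^{1-j}/(|U|\vee b^2)$ between $U$ and $U+k\beta(u)$, which gives
\[
\iota\le C\,|V|\Bigl(\frac{2^{-j}k}{|U|\vee b^2}+1\Bigr).
\]
As $|V|\le|U|+d$, in both cases
\[
\iota\le C\,2^{-j}k\Bigl(\ind_{\{|U|\le b\}}\Bigl(1\wedge\frac{|U|}{b^2}\Bigr)+\frac d{b^2}\Bigr)+C(b+d).
\]
By considering separately the cases $|V|<b^3$ and $|V|>2b$, we see that
\[
\ind_{\{|U|\le b\}}\Bigl(1\wedge\frac{|U|}{b^2}\Bigr)\le\ind_{\{b^3\le|V|\le2b\}}+b+\frac d{b^2}.
\]
Let $O_j:=\EE\int_0^T\ind_{\{b_j^3\le|V_t|\le2b_j\}}\,\ud t$. Recalling $\|d\|\le Cb^3$ and \eqref{eq:V}, we obtain
\[
\|V\|\le C\,b_j+C\,2^{-j}K(\varepsilon_j)\,(O_j+b_j).
\]

\emph{Step 3: summing over the ranges.} We have $2b_{j+2}=2b_j^4<b_j^3$. So each real number lies in at most two of the intervals $[b_j^3,2b_j]$, and $\sum_j(O_j+b_j)\le2T+1$. By Step 2,
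\[
\bigl(\|V\|-Cb_i\bigr)\frac{2^j}{K(\varepsilon_j)}\le C\,(O_j+b_j),\qquad i\le j\le n .
\]
Summing over $j$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
We have $\int_{\varepsilon_{j+1}}^{\varepsilon_j}\ud t/(tK(t))\le(3/c)\,2^j/K(\varepsilon_j)$. By \eqref{eq:div}, the series $\sum_j2^j/K(\varepsilon_j)$ therefore diverges. For uniqueness, apply Proposition \ref{prop:stab} with $\vartheta_1=\vartheta_2=0$, and let $n\to\infty$ and then $i\to\infty$.

For existence, we work in the augmented filtration of $(B,L)$. For $\vartheta>0$, the kernel $K_\vartheta$ is completely monotone and bounded. By \cite[Corollary 5.3 and Lemma 2.2]{AS24}, Equation \eqref{eq:CIR} with such a kernel has a non-negative c\`adl\`ag solution whose first moment is bounded on $[0,T]$. Let $X^\vartheta$ be its process of left limits. By Proposition \ref{prop:stab}, the family $(X^\vartheta)$ is Cauchy for $\|\cdot\|$ as $\vartheta\to0$. Its limit $X$ is predictable and non-negative, and \eqref{eq:conv} and \eqref{eq:shift} allow us to pass to the limit in the equation.
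\end{proof}

\section{Applications: rough Heston and L\'evy-driven Volterra equations}\label{sec:app}

We begin with the rough Heston variance, in a form that does not refer to any particular driving noise.

\begin{cor}\label{cor:heston}
Let $K$ be the fractional kernel \eqref{eq:frac}, and let $\sigma_0>0$, $\kappa\in\R$ and $X_0,a\ge0$ with $X_0+a>0$. On a Wiener--Poisson space, there is no pair of a continuous adapted process $X\ge0$ and a continuous local martingale $M$ such that
\[
X_t=X_0+\int_0^tK(t-s)(a-\kappa X_s)\,\ud s+\int_0^tK(t-s)\,\ud M_s,\qquad\langle M\rangle_t=\sigma_0^2\int_0^tX_s\,\ud s,\qquad t\le T .
\]
\end{cor}

\begin{proof}
Take the product with a space carrying one more Brownian motion $W^0$. The result is again a Wiener--Poisson space. By L\'evy's theorem,
\[
B:=\int\ind_{\{X>0\}}\frac{\ud M}{\sigma_0\sqrt X}+\int\ind_{\{X=0\}}\,\ud W^0
\]
is a Brownian motion, and $M=\sigma_0\int\sqrt X\,\ud B$. So $X$ solves \eqref{eq:CIR} with $\eta_0=0$. This contradicts Theorem \ref{thm:main} with $\gamma=1/2$.
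\end{proof}

Hence no filtration that carries the rough Heston model is Brownian, under the pricing probability or under any equivalent one. The corollary also rules out strong solutions of every reformulation of the equation with the same martingale dynamics. An example is the white-noise form in the style of \cite{DL12}, where $M_t=\sigma_0\int_0^t\int_0^{X_s}W(\ud s,\ud u)$.

\begin{cor}\label{cor:power}
Let $K$ be the kernel \eqref{eq:frac}, $\eta=0$, and $\sigma(x)=\sigma_0x^\gamma$ with $\sigma_0>0$ and $1/2\le\gamma<1/(2H+1)$. Let $\mu$ be Lipschitz with $\mu(0)\ge0$ and $X_0+\mu(0)>0$. Then \eqref{eq:SVE} has no continuous non-negative solution on a Wiener--Poisson space.
\end{cor}

\begin{proof}
Assumptions \ref{ass:coef} and \ref{ass:sing} hold, and continuous solutions satisfy the moment condition of Definition \ref{def:sol}. So Theorem \ref{thm:main} applies.
\end{proof}

In this setting, continuous non-negative weak solutions exist by \cite[Theorem 3.6]{AJLP19}. By the Yamada--Watanabe theorem in the form of \cite{Kur14}, pathwise uniqueness would produce a solution in the filtration of $B$. Corollary \ref{cor:power} thus contains the non-uniqueness theorems of \cite{Hub26a,Neu26}, and those of \cite{XZ26,Hub26b} for this kernel and this range of $\gamma$. The bound on $\gamma$ cannot be raised: for constant $\mu$ and $1/(2H+1)<\gamma\le1$, pathwise uniqueness holds by \cite{MS15}, so that a strong solution exists.

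We finally return to the question of \cite{AS24} for the equation with alpha-stable jumps.

\begin{cor}\label{cor:log}
Consider Equation \eqref{eq:CIR} with $X_0+a>0$ and a completely monotone, locally square-integrable kernel $K$.
\begin{enumerate}
\item[(i)] If $K(t)=O(\log(1/t))$ as $t\to0$, there is a pathwise unique non-negative strong solution.
\item[(ii)] If $K(t)\ge c\log^m(1/t)$ near $0$ for some $c>0$ and $m>1$, there is no non-negative solution on any Wiener--Poisson space. This covers every fractional kernel \eqref{eq:frac}.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Theorem \ref{thm:strong}. For (ii), we check \eqref{eq:crit} with $\gamma=1/2$. Since $\bar K(t)\ge tK(t)$, the function $1/\bar K$ is integrable at zero. By Lemma \ref{lem:res}, $\bar\ell(t)\le2/K(t)$. With $b_j=\exp(-2^j)$ and $j$ large, the Cauchy--Schwarz inequality gives
\[
\int_{b_{j+1}}^{b_j}\sqrt{\frac{\ell(t)}t}\,\ud t\le\bigl(2^j\,\bar\ell(b_j)\bigr)^{1/2}\le C\,2^{-j(m-1)/2}.
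\]
These bounds are summable, so Theorem \ref{thm:main} applies.
\end{proof}

For every $m>0$, the kernel $K(t)=m\int_1^\infty e^{-\lambda t}(\log\lambda)^{m-1}\lambda^{-1}\,\ud\lambda$ is completely monotone and equivalent to $\log^m(1/t)$ at zero. Both regimes therefore occur among unbounded kernels.

\begin{rem}\label{rem:gap}
Conditions \eqref{eq:crit} and \eqref{eq:div} leave a narrow gap. For kernels of order $\log(1/t)\,(\log\log(1/t))^m$, the computations above give strong well-posedness of \eqref{eq:CIR} if $m\le1$, and non-existence on Wiener--Poisson spaces if $m>2$. We do not settle the range $1<m\le2$. Theorem \ref{thm:main} also says nothing about \eqref{eq:CIR} with $\sigma_0=0$.
\end{rem}

\appendix
\section{Auxiliary results}\label{app}

\begin{lem}\label{lem:res}
Let $K:(0,\infty)\to(0,\infty)$ be completely monotone and locally integrable. There is a completely monotone, locally integrable function $\ell$ such that $K/K(0+)+K*\ell=1$, with the convention $1/\infty=0$.
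\begin{enumerate}
\item[(i)] If $K(0+)=\infty$, then $\ell>0$, $\ell(0+)=\infty$, and $\bar K(t)\,\bar\ell(t)\le2t$ for all $t>0$.
\item[(ii)] If $K\in C^2([0,\infty))$, then $\ell\in C^1([0,\infty))$.
\end{enumerate}
\end{lem}

\begin{proof}
The existence of $\ell$ is \cite[Chapter 5, Theorem 5.4]{GLS90}. In case (i), $\ell$ is completely monotone and not identically zero, hence positive. The inequality $1\le\ell(0+)\bar K(t)$ for all $t>0$ forces $\ell(0+)=\infty$. Moreover $\bar K(t)\bar\ell(t)\le\int_0^{2t}K*\ell=2t$. In case (ii), differentiation gives $K(0)\,\ell=-K'/K(0)-K'*\ell$. This identity shows first that $\ell$ is continuous on $[0,\infty)$, and then that it is $C^1$.
\end{proof}

\begin{lem}\label{lem:gron}
Let $J,f\in L^1(0,T)$ be non-negative, and suppose that $f\le A+J*f$ almost everywhere for a constant $A\ge0$. Then $f\le CA$ almost everywhere, where $C$ depends only on $J$ and $T$.
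\end{lem}

\begin{proof}
Choose $\lambda\ge0$ such that $\int_0^Te^{-\lambda t}J(t)\,\ud t\le1/2$. Multiply the inequality by $e^{-\lambda t}$ and iterate it. The remainder tends to zero in $L^1$, which gives $e^{-\lambda t}f(t)\le2A$ almost everywhere.
\end{proof}

\begin{thebibliography}{BEKSY98}

\bibitem[AJEE19]{AJEE19} E.~Abi Jaber and O.~El Euch. Multifactor approximation of rough volatility models. \emph{SIAM J. Financial Math.}, 10(2):309--349, 2019.

\bibitem[AJLP19]{AJLP19} E.~Abi Jaber, M.~Larsson, and S.~Pulido. Affine Volterra processes. \emph{Ann. Appl. Probab.}, 29(5):3155--3200, 2019.

\bibitem[AS24]{AS24} A.~Alfonsi and G.~Szulda. On non-negative solutions of stochastic Volterra equations with jumps and non-Lipschitz coefficients. arXiv:2402.19203, 2024.

\bibitem[BEKSY98]{BEKSY98} M.~T. Barlow, M.~\'Emery, F.~B. Knight, S.~Song, and M.~Yor. Autour d'un th\'eor\`eme de Tsirelson sur des filtrations browniennes et non browniennes. In \emph{S\'eminaire de Probabilit\'es XXXII}, pages 264--305. Springer, 1998.

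\bibitem[BJ26]{BJ26} A.~Bourdon and T.~Jeannin. Moments in rough Bergomi and boundary attainment in rough Heston. arXiv:2606.07482, 2026.

\bibitem[DFST96]{DFST96} L.~Dubins, J.~Feldman, M.~Smorodinsky, and B.~Tsirelson. Decreasing sequences of $\sigma$-fields and a measure change for Brownian motion. \emph{Ann. Probab.}, 24(2):882--904, 1996.

\bibitem[DL12]{DL12} D.~A. Dawson and Z.~Li. Stochastic equations, flows and measure-valued processes. \emph{Ann. Probab.}, 40(2):813--857, 2012.

\bibitem[EER19]{EER19} O.~El Euch and M.~Rosenbaum. The characteristic function of rough Heston models. \emph{Math. Finance}, 29(1):3--38, 2019.

\bibitem[FGW26]{FGW26} M.~Friesen, S.~Gerhold, and K.~Wiedermann. Boundary behaviour of the Volterra square-root process. arXiv:2606.07290, 2026.

\bibitem[GLS90]{GLS90} G.~Gripenberg, S.-O. Londen, and O.~Staffans. \emph{Volterra Integral and Functional Equations}. Cambridge University Press, 1990.

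\bibitem[Hub26a]{Hub26a} F.~Huber. Pathwise non-uniqueness of the rough CIR and the rough Heston model. arXiv:2612.01310, 2026.

\bibitem[Hub26b]{Hub26b} F.~Huber. When does pathwise uniqueness fail for stochastic Volterra equations? A kernel criterion and the Mytnik--Salisbury threshold. arXiv:2612.11270, 2026.

\bibitem[Kur14]{Kur14} T.~G. Kurtz. Weak and strong solutions of general stochastic models. \emph{Electron. Commun. Probab.}, 19(58):1--16, 2014.

\bibitem[MS15]{MS15} L.~Mytnik and T.~S. Salisbury. Uniqueness for Volterra-type stochastic integral equations. arXiv:1502.05513, 2015.

\bibitem[Neu26]{Neu26} E.~Neuman. Pathwise nonuniqueness in the rough Heston model. arXiv:2612.02277, 2026.

\bibitem[PS22]{PS22} D.~J. Pr\"omel and D.~Scheffels. Pathwise uniqueness for singular stochastic Volterra equations with H\"older coefficients. arXiv:2212.08029, 2022.

\bibitem[PS23]{PS23} D.~J. Pr\"omel and D.~Scheffels. Stochastic Volterra equations with H\"older diffusion coefficients. \emph{Stochastic Process. Appl.}, 161:291--315, 2023.

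\bibitem[Tsi97]{Tsi97} B.~Tsirelson. Triple points: from non-Brownian filtrations to harmonic measures. \emph{Geom. Funct. Anal.}, 7(6):1096--1142, 1997.

\bibitem[War99]{War99} J.~Warren. On the joining of sticky Brownian motion. In \emph{S\'eminaire de Probabilit\'es XXXIII}, pages 257--266. Springer, 1999.

\bibitem[Xio13]{Xio13} J.~Xiong. Super-Brownian motion as the unique strong solution to an SPDE. \emph{Ann. Probab.}, 41(2):1030--1054, 2013.

\bibitem[XZ26]{XZ26} J.~Xiong and J.~Zheng. Pathwise nonuniqueness for fractional Volterra equations in the subcritical regime. arXiv:2612.05782, 2026.

\bibitem[YW71]{YW71} T.~Yamada and S.~Watanabe. On the uniqueness of solutions of stochastic differential equations. \emph{J. Math. Kyoto Univ.}, 11(1):155--167, 1971.

\bibitem[Zac08]{Zac08} R.~Zacher. Boundedness of weak solutions to evolutionary partial integro-differential equations with discontinuous coefficients. \emph{J. Math. Anal. Appl.}, 348(1):137--149, 2008.

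\end{thebibliography}

\end{document}
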